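\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nw}[1]{|#1|_{\rm w}}
\newcommand{\ns}[1]{|#1|_{\rm s}}

\begin{document}

\title{Perturbation Theory and Asymptotic Freedom for Two-Dimensional Sigma Models in the Infinite-Volume Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
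\maketitle

\section*{Abstract}
We study lattice sigma models on $\Z^2$ with values in an arbitrary orbit of a compact group, among them the $O(N)$, $\mathbb{CP}^{N-1}$ and principal chiral models. Although these models have no long-range order, we prove that the expansion around an ordered configuration is asymptotic to all orders for invariant correlation functions, in every translation-invariant Gibbs state. At inverse temperature $\beta$, the truncated series is accurate up to $\exp(-c\beta^{1/10})$ at all distances below $\exp(c\beta^{1/5})$. As a consequence, the effective coupling of the three models named above runs according to the one-loop law of Polyakov and Friedan up to distance $\exp(\beta^{1/15})$.

\tableofcontents

\section{Introduction}

Much of what is believed about nonlinear field theories rests on expansions around a Gaussian approximation, and it is often unclear whether these survive the infinite-volume limit. We treat this question for two-dimensional sigma models, which describe planar magnets and serve as a testing ground for four-dimensional gauge theory.

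Polyakov \cite{Pol} found from the low-temperature expansion that the $O(N)$ model with $N\ge3$ is asymptotically free: its effective coupling grows with the distance. Friedan \cite{Fri} identified the rate of growth with the Ricci curvature of the target. The expansion is made around a constant configuration, although no magnetization exists in two dimensions \cite{DS}. Accordingly, its terms are infrared divergent. Elitzur \cite{Eli} conjectured, and David \cite{Dav} proved, that the divergences cancel for $O(N)$-invariant observables. Hasenfratz \cite{Has} set up the expansion on a finite torus.

These are statements about formal series, and they leave open whether the limits $\beta\to\infty$ and $L\to\infty$ of low temperature and large volume commute. Patrascioiu and Seiler \cite{PS} showed that, in the non-abelian case, the termwise limit depends on the boundary conditions from order $\beta^{-2}$ on. On this basis they questioned both the standard expansion and asymptotic freedom (see also \cite{Sei}). Arguments in favor of the standard expansion were given in \cite{NNW}.

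For the abelian plane rotator, the expansion was justified by Bricmont, Fontaine, Lebowitz, Lieb and Spencer \cite{BFLLS}. In dimension three and higher, where there is long-range order, the $O(N)$ model was treated by Balaban's multiscale analysis \cite{Bal,BO}, and by Giuliani and Ott \cite{GO} through an extension of the method of \cite{BFLLS}. In two dimensions, Kupiainen \cite{Kup} controlled the $1/N$ expansion, and Gawedzki and Kupiainen \cite{GK} proved asymptotic freedom for a hierarchical model. The decay of correlations at the largest distances is a separate problem, which we do not address (see \cite{GM} for recent work on the two-dimensional Heisenberg model).

Here we prove that the two limits commute for periodic boundary conditions, to all orders and for every compact orbit as target (Theorem~\ref{thm:main}). The standard series is therefore the true asymptotic expansion of the infinite system. Our remainder bound has explicit factorial growth in the order and is polylogarithmic in the distance between the spins. This allows us to follow the running of the coupling over a stretched-exponential range of distances (Theorem~\ref{thm:AF}).

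A similar structure appears in the work of Lampart, Pickl and Spruck on the Bose polaron \cite{LPS}. There the number of excitations diverges with the volume, but after a change of representation an impurity interacts with only a bounded number of them. The condensate has to be flat only near the impurity. The infrared-singular Bogoliubov map acts only on test functions, and it is replaced by a regularization whose slowly growing norm is outweighed by a power-law rate of convergence.

Our proof has three analogous steps, with the observable in the role of the impurity. We remove the divergent fluctuations by passing to the frame of the spin at the origin. In this frame the field is flat on a large neighborhood of the origin. Finally, a regularized propagator is applied to test functions, at a cost that is logarithmic in the cutoff and with an error that is a negative power of it. No theorem of \cite{LPS} is needed. The combination of infrared bounds with integration by parts is due to \cite{BFLLS,GO}. The main new ingredient is a Dyson equation for a field-dependent self-energy (Proposition~\ref{prop:dyson}), which requires neither long-range order nor coordinates special to the sphere.

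\subsection{Definition of the Model}

\paragraph{Microscopic Hamiltonian.}
Let a compact Lie group $G$ act orthogonally on $\R^d$, and let $\cM=Go$ be the orbit of a unit vector $o$. This is a compact real-analytic submanifold, and we assume that its dimension $n$ is positive. Its normalized Riemannian volume $dS$ is $G$-invariant. The main examples are the sphere $\mathbb S^{N-1}$, the space $\mathbb{CP}^{N-1}$ inside the traceless Hermitian matrices, and $SU(N)$ inside $\mathbb C^{N\times N}$ with $G=SU(N)\times SU(N)$.

For even $L\ge4$ let $\Lambda=(\Z/L\Z)^2$, and for $L=\infty$ let $\Lambda=\Z^2$. The Hamiltonian of a configuration $S\in\cM^\Lambda$ is the sum over nearest-neighbor bonds
\begin{equation}\label{eq:H}
H=\frac12\sum_{(y,y')}|S_{y'}-S_y|^2\,.
\end{equation}
For $L<\infty$, we write $\av{\,\cdot\,}$ for the expectation with weight $e^{-\beta H}\prod_y dS_y$. For $L=\infty$, it denotes the expectation in an arbitrary translation-invariant Gibbs measure, in the sense of the DLR equations. The temperature is $T=1/\beta$.

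\paragraph{Observables.}
We consider
\begin{equation}\label{eq:F}
F=f(S_{x_1},\dots,S_{x_p})\,,\qquad |x_i|\le\ell\,,
\end{equation}
where $f$ is a $G$-invariant real polynomial and $\ell\ge2$. The basic example is the two-point function $\cG(x)=\av{S_0\cdot S_x}$.

\subsection{Spin-Wave Description}

\paragraph{Excitation Variables.}
We identify the tangent space at $o$ with $\R^n$ by an orthonormal basis $e_1,\dots,e_n$, and let $\pi$ be the tangential component of $S-o$. Near $o$, the orbit is the analytic graph
\begin{equation}\label{eq:graph}
S(\pi)=o+\pi+\tfrac12\II(\pi,\pi)+O(|\pi|^3)\,,
\end{equation}
where $\II$ is the second fundamental form and the nonlinear terms are normal vectors. We set
\[
h_1=\Big|\sum_\alpha\II(e_\alpha,e_\alpha)\Big|^2\,,\qquad
h_2=\sum_{\alpha,\alpha'}|\II(e_\alpha,e_{\alpha'})|^2\,.
\]
By the Gauss equation, the scalar curvature of $\cM$ is $\Scal=h_1-h_2$.

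\paragraph{The Formal Expansion.}
For $L<\infty$, invariance allows us to fix $S_0=o$. Then $H$ has a unique minimum, which is nondegenerate, and Laplace's method expands $\av F$ in powers of $T$. This is standard perturbation theory with periodic boundary conditions. Its error bounds depend on $L$. In the limit $L\to\infty$, the coefficients involve the potential kernel
\begin{equation}\label{eq:a}
a(x)=\int_{[-\pi,\pi]^2}\frac{1-\cos(k\cdot x)}{4-2\cos k_1-2\cos k_2}\frac{dk}{(2\pi)^2}
=\frac{\log|x|_2}{2\pi}+\kappa+O(|x|^{-2})\,.
\end{equation}
Here $\kappa$ is a constant \cite[Theorem~4.4.4]{LL}, and $\Delta a=\delta_0$.

\section{Main Results}

We first state the expansion and its consequence for the running coupling. We then give the approximation theorem from which both follow.

\subsection{Infinite-Volume Expansion}

\begin{theorem}[Validity of Perturbation Theory]\label{thm:main}
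Let $F$ be as in \eqref{eq:F} and $L\le\infty$. There are real numbers $c_j^L(F)$, independent of $\beta$ and of the choice of the Gibbs measure, such that for all $\beta>0$ and $k\ge1$
\begin{equation}\label{eq:main}
\Big|\av F-\sum_{j<k}c_j^L(F)\,\beta^{-j}\Big|
\le C_f\left(\frac{C\,(k^{10}+\log^5\ell)}{\beta}\right)^{k}.
\end{equation}
The constant $C$ depends only on the target, and $C_f$ only on the target and on $f$. Moreover, $c_j^L(F)\to c_j^\infty(F)$ as $L\to\infty$, for every $j$.
\end{theorem}

The proof is given in Section~\ref{sec:removal}.

\begin{rem}\leavevmode
\begin{itemize}
\item[i)] Asymptotic coefficients are unique. Hence, for $L<\infty$, the $c_j^L(F)$ are those of Laplace's method. The existence of their limits, that is, the cancellation of the infrared divergences, is part of the conclusion.
\item[ii)] If $\log\ell\le c\beta^{1/5}$, a choice of $k$ proportional to $\beta^{1/10}$ makes the error at most $C_f\exp(-c\beta^{1/10})$. In particular, all translation-invariant Gibbs measures agree on $F$ to this accuracy.
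\item[iii)] The first coefficients are computed in Appendix~\ref{app:second}. For $L=\infty$,
\begin{equation}\label{eq:second}
\cG(x)=1-\frac{n\,a(x)}{\beta}+\frac{h_2}{\beta^2}\Big(\frac{a(x)^2}{2}-\frac{a(x)}4\Big)
+O\Big(\frac{\log^{15}(2+|x|)}{\beta^3}\Big)\,.
\end{equation}
For nearest neighbors in the $O(N)$ model, this is $1-\frac{N-1}{4\beta}-\frac{N-1}{32\beta^2}+O(\beta^{-3})$. This fixes the second-order term of the internal energy, which is the order at which the ambiguity of \cite{PS} appears.
\end{itemize}
\end{rem}

\paragraph{The Running Coupling.}
We now assume that $\cM$ is minimal in the unit sphere, meaning $\sum_\alpha\II(e_\alpha,e_\alpha)=-no$. This holds in the three examples, whose Laplacians are Casimir operators acting as scalars on $\R^d$. To first order, $\log\cG(x)=-nTa(x)$. We therefore define the effective coupling at distance $x$ by
\begin{equation}\label{eq:g}
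g(x)=\frac{\log\cG(x)-\log\cG(2x)}{n\,\big(a(2x)-a(x)\big)}\,.
\end{equation}

\begin{theorem}[Asymptotic Freedom]\label{thm:AF}
Let $\cM$ be minimal in the unit sphere and $L=\infty$. There are constants $C>0$ and $c_{\cM}\in\R$ such that, for $\beta\ge C$ and $C\le|x|\le\exp(\beta^{1/15})$,
\begin{equation}\label{eq:AF}
\frac1{g(x)}=\beta-\frac{\Scal}{2\pi n}\log|x|_2-c_{\cM}
+O\Big(\frac1{|x|^2}+\frac{\log^{15}|x|}{\beta}\Big)\,.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:AF}]
Minimality gives $h_1=n^2$, so that $n^2-h_2=\Scal$. Taking the logarithm in \eqref{eq:second} yields
\[
-\log\cG(x)=nTa(x)+T^2\Big(\frac{\Scal}2a(x)^2+\frac{h_2}4a(x)\Big)+O(T^3\log^{15}|x|)\,.
\]
By \eqref{eq:a}, the denominator in \eqref{eq:g} is bounded away from zero for large $|x|$. Hence
\[
g(x)=T+T^2\Big(\frac{\Scal}{2n}\big(a(x)+a(2x)\big)+\frac{h_2}{4n}\Big)+O(T^3\log^{15}|x|)\,.
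\]
We invert and insert \eqref{eq:a}. This gives \eqref{eq:AF} with $c_{\cM}=\frac{\Scal}n\big(\kappa+\frac{\log2}{4\pi}\big)+\frac{h_2}{4n}$.
\end{proof}

\begin{rem}
For $\mathbb S^{N-1}$, $\mathbb{CP}^{N-1}$ and $SU(N)$, the constant $\Scal/n$ equals $N-2$, $N-1$ and $N^2/2$, respectively. The exponents in both theorems are not optimal. Our method does not reach the distances $e^{c\beta}$, at which $g$ is expected to change by a finite factor. It also says nothing about Gibbs measures that are not translation invariant, should any exist.
\end{rem}

\subsection{Polynomial Approximation}

\begin{theorem}[Approximation with Exponentially Small Error]\label{thm:poly}
There are constants $c_*,m_*>0$ such that the following holds. Let $F$ be as in \eqref{eq:F}, let $m\ge\max\{m_*,\sqrt{\log\ell}\}$ be an integer, and set $t_m=c_*m^{-10}$. For every $L\le\infty$ there is a real polynomial $P_m^L$, independent of $\beta$ and of the Gibbs measure, with
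\begin{align}
|P_m^L(\zeta)|&\le C_f&&\text{for }\zeta\in\mathbb C,\ |\zeta|\le t_m\,,\label{eq:P1}\\
|\av F-P_m^L(T)|&\le C_f2^{-m}&&\text{for }0<T\le t_m/9\,.\label{eq:P2}
\end{align}
If $L\ge10e^{3m^2}$, then $P_m^L=P_m^\infty$.
\end{theorem}

The proof occupies Sections~\ref{sec:flat} to \ref{sec:iteration}.

\subsection{Notation}

\begin{enumerate}
\item The constants $C,c>0$ depend only on the target, and $C_f$ also on $f$. Their values may vary between occurrences.
\item For lattice points, $|x|$ is the maximum norm and $|x|_2$ the Euclidean norm. Distances refer to the maximum norm, and the position of a bond is its midpoint.
\item Bonds $b=(y,y')$ are oriented in the positive coordinate directions. We write $\nabla u(b)=u(y')-u(y)$ and $-\Delta=\nabla^*\nabla$. For functions on bonds, called bond fields, we set $(\phi,\phi')=\sum_b\phi(b)\cdot\phi'(b)$.
\item A flow from $y$ to $z$ is a real bond field $\phi$ with $(\phi,\nabla u)=u(z)-u(y)$ for all $u$.
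\item The lattice inversion acts by $(\iota u)(y)=u(-y)$ and $(\iota\phi)(y,y')=-\phi(-y',-y)$. Thus $\nabla\iota=\iota\nabla$.
\item We fix $X_1,\dots,X_n$ in the Lie algebra of $G$ with $X_\alpha o=e_\alpha$. By $D_z^\alpha$ we denote the derivative in the variable $S_z$ along the vector field $X_\alpha S_z$, and $D_z=(D_z^1,\dots,D_z^n)$.
\end{enumerate}

\section{Local Order}\label{sec:flat}

In this section we pass to the frame of the spin at the origin. We derive the only two properties of the state that are used later: an integration by parts formula, and flatness around the origin.

\subsection{The Pinned State}

For $b=(y,y')$, define the current $J(b)\in\R^n$ by $J^\alpha(b)=X_\alpha S_y\cdot S_{y'}$. Since $X_\alpha$ is antisymmetric, we have for $v_y,v_{y'}\in\R^n$
\begin{equation}\label{eq:noether}
(v_y\cdot D_y+v_{y'}\cdot D_{y'})\tfrac12|S_{y'}-S_y|^2=(v_{y'}-v_y)\cdot J(b)\,.
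\end{equation}
For the same reason, $J^\alpha(b)=\frac12X_\alpha(S_y+S_{y'})\cdot(S_{y'}-S_y)$. Near $o$, we write $S_{y'}-S_y$ as the integral of the derivative of \eqref{eq:graph} along the segment from $\pi_y$ to $\pi_{y'}$. This gives
\begin{equation}\label{eq:A}
J(b)=\big(1-A(\pi_y,\pi_{y'})\big)\nabla\pi(b)\,,
\end{equation}
where the $n\times n$ matrix $A$ is analytic, unchanged under exchange of its two arguments, and satisfies $A(0,0)=0$.

\begin{lemma}[Integration by Parts]\label{lem:ibp}
There is a probability measure $\PP_o$ on configurations with $S_0=o$, with expectation $\av{\,\cdot\,}_o$, that has the following properties.
\begin{itemize}
\item[i)] It agrees with $\av{\,\cdot\,}$ on bounded $G$-invariant functions.
\item[ii)] Let $v_z$, $z\in\Lambda$, be smooth $\R^n$-valued functions of one finite set of spins. Assume that $v_0=0$ and that $v_z$ is the same function for all but finitely many $z$. Then
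\begin{equation}\label{eq:ibp}
T\sum_z\av{D_z\cdot v_z}_o=\av{(\nabla v,J)}_o\,.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ibp}]
We average the measure over $G$. This preserves the DLR equations and all invariant expectations. Let $H_0$ consist of the four terms of $H$ that contain $S_0$, and write $S'=(S_y)_{y\ne0}$. By the DLR equation at the origin, the averaged measure has the form $e^{-\beta H_0(S_0,S')}dS_0\,\mu'(dS')$, with a finite $G$-invariant measure $\mu'$. We set $\PP_o=e^{-\beta H_0(o,S')}\mu'(dS')$. For invariant $\Phi$, the integral $\int\Phi\,e^{-\beta H_0}d\mu'$ does not depend on $S_0$. This proves i) and the normalization.

By linearity, it suffices to prove ii) in two cases. If $v$ is supported at one site $z\neq0$, we use the DLR equation at $z$, the invariance of $dS_z$, and \eqref{eq:noether}. If $v_z=w$ for all $z\ne0$, the invariance of $\mu'$ gives
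\[
\sum_{z\ne0}\int D_z\cdot\big(w\,e^{-\beta H_0}\big)d\mu'=0\,.
\]
By \eqref{eq:noether} this is \eqref{eq:ibp}, since $\nabla v$ vanishes except on the four bonds at the origin.
\end{proof}

\subsection{Flatness Around the Origin}

We use Gaussian domination \cite[Theorem~2.1]{FSS}, which holds for any single-spin distribution: on an even torus, every $\R^d$-valued bond field $h$ satisfies
\begin{equation}\label{eq:GD}
\big\langle e^{\beta(h,\nabla S)}\big\rangle\le e^{\beta\|h\|_2^2/2}\,.
\end{equation}
The passage from tori to all translation-invariant Gibbs measures follows an idea of Biskup and Koteck\'y \cite{BK}.

\begin{lemma}[Flatness]\label{lem:flat}
For all $L\le\infty$, $\beta,s>0$ and $y\in\Lambda$,
\[
\PP_o\big(|S_y-o|\ge s\big)\le2d\exp\Big(-\frac{c\beta s^2}{\log(2+|y|)}\Big)\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Let $y\ne0$. By Lemma~\ref{lem:ibp}~i), we have to bound $\PP(|S_y-S_0|\ge s)$ in the original measure $\PP$. Let $\phi$ be the finitely supported flow from $0$ to $y$ of Lemma~\ref{lem:flow}, so that $\|\phi\|_2^2\le C\log(2+|y|)$. For a unit vector $e\in\R^d$ set
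\[
E=\{(\phi e,\nabla S)\ge s\}\,,\qquad q=\exp\big(-\beta s^2/(2\|\phi\|_2^2)\big)\,.
\]
It suffices to show $\PP(E)\le q$, and to apply this with $s/\sqrt d$ to the $2d$ signed coordinate vectors. For $L<\infty$, the bound follows from \eqref{eq:GD} with $h=s\phi e/\|\phi\|_2^2$ and Markov's inequality.

Let $L=\infty$. Take a square of $r\times r$ sites that supports $\phi$, and tile a larger square $Q$ with $k^2$ translates of it, where $k$ is even. Let $E_i$ be the corresponding translates of $E$. The translated flows have disjoint supports. With periodic boundary conditions on $Q$, the same argument therefore bounds the probability of $\bigcap_{i\in I}E_i$ by $q^{|I|}$. For $\lambda>0$, the periodic expectation of $\prod_i(1+\lambda1_{E_i})$ is thus at most $(1+\lambda q)^{k^2}$.

By the DLR equations, the marginal of $\PP$ on $Q$ has density at most $e^{C\beta kr}$ with respect to the periodic measure. Jensen's inequality and translation invariance now give
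\[
k^2\,\PP(E)\log(1+\lambda)\le C\beta kr+k^2\log(1+\lambda q)\,.
\]
We let $k\to\infty$ and then $\lambda\to0$.
\end{proof}

\section{Control of the Spin-Wave Interaction}\label{sec:control}

\paragraph{Overview of the Method.}
If $J$ were equal to $\nabla\pi$, then \eqref{eq:ibp} with a Green function in place of $v$ would exchange a factor $\pi_x$ for a factor $T$. To account for the matrix $A$ in \eqref{eq:A}, we let $v$ depend on the field. The divergence of $v$ then produces a new term, whose direct estimate loses a power of the distance $|x|$. We deal with this term in two steps.
\begin{description}
\item[1. Localization.] By inversion symmetry, the new term is built from a bond field that vanishes on constant configurations. This field can be written as a kernel applied to $\nabla\pi$, with only logarithmic losses.
\item[2. Resummation.] This kernel enters in the same way as $A$. It can therefore be absorbed into a self-energy, which solves a Dyson equation.
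\end{description}

Throughout the section, $M$ is a large integer and
\begin{equation}\label{eq:par}
\varrho=c_1/M\,,\qquad t=c_2\varrho^2/M^3\,,\qquad16\le R\le e^M\,.
\end{equation}
The small constants $c_1,c_2$ are chosen in the proof of Proposition~\ref{prop:dyson}. Until then, no constant depends on them. We use the regularized Green function $\Gamma$ of Lemma~\ref{lem:prop}, with $-\Delta\Gamma=\delta_0-p$ and cutoff scale $R$, and set
\[
\gamma_z=\nabla\Gamma(\,\cdot-z)\,,\qquad\Pi\phi=\nabla(\Gamma*\nabla^*\phi)\,.
\]
The operator $\Pi$ is self-adjoint and commutes with $\iota$. Moreover,
\begin{equation}\label{eq:Pi}
\Pi\nabla u=\nabla u-\nabla(p*u)\,,\qquad\iota\gamma_z=\gamma_{-z}\,,\qquad\|\gamma_z\|_2^2\le CM\,.
\end{equation}

\subsection{Series and Kernels}

\paragraph{Series.}
We work with power series $\Phi=\sum_{\fm}\Phi_{\fm}\fm$ in $T$ and finitely many of the variables $\pi_y^\alpha$, $y\in\Lambda$, including $y=0$. The coefficients are real numbers, vectors or matrices. For a monomial $\fm$ of degree $k$ in $\pi$ and degree $j$ in $T$, we set $\|\fm\|=\varrho^kt^j$ and call $k+2j$ its weight. The norm $\|\Phi\|=\sum_{\fm}|\Phi_{\fm}|\|\fm\|$ is submultiplicative.

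We write $[\Phi]$ for the part of $\Phi$ of weight less than $M$, and $\Phi\equiv\Phi'$ if $[\Phi]=[\Phi']$. In the chart \eqref{eq:graph}, $D_z^\alpha$ is a vector field in $\pi_z$ with analytic coefficients. It therefore lowers the weight by at most one and introduces no new sites. For small $\varrho$,
\begin{equation}\label{eq:D}
\sum_{z,\alpha}\|D_z^\alpha\Phi\|\le CM\varrho^{-1}\|\Phi\|\qquad\text{if }\Phi=[\Phi]\,.
\end{equation}

\paragraph{Kernels.}
A kernel $K$ assigns to each pair of bonds an $n\times n$ matrix of series $K(b,b')$, covariantly under translations. It acts on bond fields by $K\phi(b)=\sum_{b'}K(b,b')\phi(b')$. We say that $K$ has range $r$ if $K(b,b')$ vanishes unless $b'$ is within distance $r$ of $b$, and contains only sites within distance $r$ of $b$. All our kernels have finite range. We call $K$ \emph{even} if $K(\iota\pi)\iota=\iota K(\pi)$. Both $\Pi$ and the diagonal kernel $A$ are even.

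If $K$ has range $r\ge1$, we set
\begin{align*}
N_{\rm w}(K,r)&=r\max_b\Big(\sum_{b'}\|K(b,b')\|^2\Big)^{1/2}\,,\\
N_{\rm s}(K,r)&=r\max_b\sum_{\fm}\|\fm\|\Big(\sum_{b'}|K_{\fm}(b,b')|^2\Big)^{1/2}\,.
\end{align*}
The weak norm $\nw K$ is the infimum of $\sum_iN_{\rm w}(K_i,r_i)$ over all finite decompositions $K=\sum_iK_i$ into kernels of ranges $r_i\ge1$. The strong norm $\ns K$ is defined in the same way from $N_{\rm s}$. It requires $b'$ to be spread out even when the monomial is fixed.

Truncation does not increase either norm, and $\nw K\le\ns K$ by Minkowski's inequality. From Lemma~\ref{lem:prop} and $A(0,0)=0$ we obtain, for small $\varrho$,
\begin{equation}\label{eq:PiA}
\nw\Pi\le CM\,,\qquad\ns A\le C_0\varrho\,.
\end{equation}

\begin{lemma}[Kernel Estimates]\label{lem:kernel}\leavevmode
\begin{itemize}
\item[i)] The row and column sums of $\|K(b,b')\|$ are at most $C\nw K$.
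\item[ii)] Let $\psi\ge0$ be a bond field supported within distance $r\ge1$ of some bond, and let $K$ have range $r'\ge1$. Then
\begin{equation}\label{eq:young}
\Big(\sum_{b''}\Big(\sum_{b'}\psi(b')\|K(b',b'')\|\Big)^2\Big)^{1/2}
\le\frac{Cr}{r+r'}\,\|\psi\|_2\,N_{\rm w}(K,r')\,.
\end{equation}
\item[iii)] $\nw{KK'}\le C\nw K\nw{K'}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
A ball of radius $r$ contains at most $Cr^2$ bonds, so the bound on the row sums follows from Cauchy--Schwarz. By translation covariance, a column sum is at most twice the largest row sum.

By i) and the Schur test, the left side of \eqref{eq:young} is at most $C\|\psi\|_2N_{\rm w}(K,r')$. By Minkowski's inequality, it is also at most $\|\psi\|_1N_{\rm w}(K,r')/r'$, and $\|\psi\|_1\le Cr\|\psi\|_2$. The smaller of these two bounds gives ii). Ranges add under multiplication, so iii) follows from ii), applied to each pair of pieces in decompositions of $K$ and $K'$.
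\end{proof}

\subsection{The Self-Energy}

\begin{lemma}[Localization]\label{lem:loc}
Let $B=[B]$ and $U$ be even kernels of range $e^{3M}$, and define the bond field
\begin{equation}\label{eq:W}
W=\sum_{z,\alpha}(D_z^\alpha B)\,U\,e_\alpha\gamma_z\,.
\end{equation}
There is an even kernel $\Sigma=\Sigma(B,U)$, bilinear in $B$ and $U$, with
\begin{equation}\label{eq:Sigma}
\Sigma\nabla\pi=[W]\,,\qquad\ns\Sigma\le CM^3\varrho^{-2}\ns B\nw U\,.
\end{equation}
Its terms of degree at most $j$ in $T$ depend only on the terms of $B$ and $U$ of degree at most $j$ in $T$. If $B$ and $U$ are homogeneous of weights $w,w'$ and have ranges $r\ge1$ and $r'\ge0$, then $\Sigma$ has range $r+r'$ and contains only weights $\ge w+w'-2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
\textit{A first-moment bound.} Let $r_b(\fm)$ be the smallest $r\ge1$ such that all sites of $\fm$ lie within distance $r$ of $b$. We claim that
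\begin{equation}\label{eq:moment}
\sum_{\fm}r_b(\fm)\,|W_{\fm}(b)|\,\|\fm\|\le CM^{3/2}\varrho^{-1}\ns B\nw U\,.
\end{equation}
Evenness plays no role in this bound. By bilinearity, we may thus replace $B$ and $U$ by single pieces of ranges $r,r'\ge1$, with $B=[B]$. Then
\[
\|W(b)\|\le\sum_{\fm}\sum_{z,\alpha}\|D_z^\alpha\fm\|
\sum_{b',b''}|B_{\fm}(b,b')|\,\|U(b',b'')\|\,|\gamma_z(b'')|\,.
\]
For fixed $\fm$ and $z$, we use Cauchy--Schwarz in $b''$, followed by \eqref{eq:Pi} and by \eqref{eq:young} with $\psi=|B_{\fm}(b,\cdot)|$. The resulting bound does not depend on $z$, so \eqref{eq:D} gives
\[
\|W(b)\|\le\frac{CM^{3/2}\varrho^{-1}}{r+r'}\,N_{\rm s}(B,r)\,N_{\rm w}(U,r')\,.
\]
Every monomial of $W(b)$ has $r_b(\fm)\le r+r'$, and \eqref{eq:moment} follows.

\textit{Constant configurations.} The field $W$ is translation covariant. Since $B$ and $U$ are even and $\iota\gamma_z=\gamma_{-z}$, it also satisfies $W(\iota\pi)=\iota W(\pi)$. Substitute the same variable for all $\pi_y$. Then $\iota\pi=\pi$, and $W(b)$ depends only on the direction of $b$, so that $\iota W=-W$. Hence $W$ vanishes after this substitution. So does $[W]$, because the substitution preserves weights.

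\textit{Construction of $\Sigma$.} Let $b$ be one of the two bonds starting at $0$. By the previous step, we do not change $[W](b)$ if we replace each of its monomials $\fm=T^j\prod_{i=1}^k\pi_{y_i}^{\alpha_i}$ by
\[
\fm-T^j\prod_{i=1}^k\pi_0^{\alpha_i}
=\sum_{l=1}^k\fm_l\,\big(\pi_{y_l}^{\alpha_l}-\pi_0^{\alpha_l}\big)\,,\qquad
\fm_l=T^j\prod_{i<l}\pi_0^{\alpha_i}\prod_{i>l}\pi_{y_i}^{\alpha_i}\,.
\]
Here the order of the factors is fixed once for each monomial. By Lemma~\ref{lem:flow}, there is a flow $\phi$ from $0$ to $y_l$, supported within distance $r_b(\fm)$ of $b$, with $\|\phi\|_2^2\le CM$. The contribution of $(\fm,l)$ to $[W](b)$ is then $K\nabla\pi(b)$, where
\[
K(b,b')=W_{\fm}(b)\,e_{\alpha_l}^{\top}\,\phi(b')\,\fm_l\,.
\]
We extend $K$ covariantly to the translates of $b$, and by zero to rows of the other direction. It has range $r_b(\fm)$ and
\[
N_{\rm s}\big(K,r_b(\fm)\big)\le CM^{1/2}\varrho^{-1}r_b(\fm)\,|W_{\fm}(b)|\,\|\fm\|\,.
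\]
Let $\Sigma'$ be the sum of these kernels over $l\le k<M$, over $\fm$, and over the two bonds $b$. By \eqref{eq:moment}, it satisfies \eqref{eq:Sigma}. The kernel $\iota\Sigma'(\iota\pi)\iota$ has the same norm and range, and it also maps $\nabla\pi$ to $[W]$. We define $\Sigma$ as the average of the two, which is even.

The passage from $[W]$ to $\Sigma$ is linear, preserves the degree in $T$, lowers the weight by one, and stays within distance $r_b(\fm)$ of $b$. Together with \eqref{eq:W}, this gives the remaining assertions.
\end{proof}

\begin{prop}[Solution of the Dyson Equation]\label{prop:dyson}
For suitable $c_1,c_2>0$ in \eqref{eq:par}, there is a kernel $U=[U]$ of range $5RM$, with $\nw U\le C$, such that
\begin{equation}\label{eq:dyson}
U(1-\Pi A)\nabla\pi=\nabla\pi+TY+Z\,,\qquad
Y=\sum_{z,\alpha}(D_z^\alpha U)\,e_\alpha\gamma_z\,,
\end{equation}
where $Z\equiv0$ and $\|Z(b)\|\le C$ for all $b$.
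\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:dyson}]
Starting from $B_0=[A]$, we define
\[
U_j=\Big[\sum_{k=0}^{M}(\Pi B_j)^k\Big]\,,\qquad
B_{j+1}=\big[A+T\,\Sigma(B_j,U_j)\big]\,.
\]
We show by induction that $B_j$ is even, that $\ns{B_j}\le2C_0\varrho$, that $B_j$ has no part of weight zero, and that its part of weight $w\ge1$ has range $5Rw-4R$. All of this holds for $B_0$.

Assume it for $B_j$. By \eqref{eq:PiA} and Lemma~\ref{lem:kernel}~iii), we have $\nw{(\Pi B_j)^k}\le(Cc_1)^k$ for $k\ge1$. We fix $c_1$ so small that $Cc_1\le\frac12$, which gives $\nw{U_j}\le2$. Since $\Pi$ has range $4R$, the part of $U_j$ of weight $w$ has range $5Rw$. In particular, Lemma~\ref{lem:loc} applies, and
\[
\ns{B_{j+1}}\le C_0\varrho+CtM^3\varrho^{-2}\,C_0\varrho=(1+Cc_2)C_0\varrho\,.
\]
We fix $c_2$ so small that $Cc_2\le1$. The parts of $B_j$ and $U_j$ of weights $w$ and $w'$ contribute to $T\Sigma$ only terms of weight at least $w+w'$ and of range $5R(w+w')-4R$. This completes the induction.

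Because of the factor $T$ in the recursion, $B_{j+1}$ and $B_j$ agree up to degree $j$ in $T$. Hence $B_{M+1}=B_M$. With $B=B_M$ and $U=U_M$, we thus have
\begin{equation}\label{eq:fixed}
B\equiv A+T\,\Sigma(B,U)\,,\qquad U(1-\Pi B)\equiv1\equiv(1-\Pi B)U\,.
\end{equation}
We apply $TD_z^\alpha$, which does not lower weights, to the last relation, and multiply by $U$ from the left. This gives $TD_z^\alpha U\equiv TU\Pi(D_z^\alpha B)U$. Therefore, by \eqref{eq:W} and \eqref{eq:Sigma},
\[
TY\equiv TU\Pi W\equiv TU\Pi\,\Sigma(B,U)\nabla\pi\,.
\]
It follows from \eqref{eq:fixed} that
\[
U(1-\Pi A)\nabla\pi-TY\equiv U(1-\Pi B)\nabla\pi\equiv\nabla\pi\,,
\]
so $Z\equiv0$. Finally, Lemma~\ref{lem:kernel} and \eqref{eq:PiA} bound the left side of \eqref{eq:dyson} at each bond by $C\varrho$. By \eqref{eq:Pi} and \eqref{eq:D}, $\|TY(b)\|\le CtM^{3/2}\varrho^{-1}\le C$. Hence $\|Z(b)\|\le C$.
\end{proof}

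\section{Infinite-Volume Approximation}

We now insert the kernel $U$ into \eqref{eq:ibp}. Each application replaces an observable by one of at most half the norm, which depends on a larger region. We enlarge the infrared cutoff at every step, so that it always lies far outside the support of the current observable.

\subsection{Iteration}\label{sec:iteration}

Let $m\ge m_*$ be an integer, with $m_*$ sufficiently large, and take $M=6m^2$ in \eqref{eq:par}. Then $t=c_*m^{-10}=t_m$, which defines $c_*$. We assume $T\le t/9$.

Let $\chi:\cM\to[0,1]$ be smooth, equal to $1$ for $|S-o|\le\varrho/6$ and to $0$ for $|S-o|\ge\varrho/3$, with first derivatives bounded by $C/\varrho$. We define the cutoff function
\[
\Xi=\prod_{|y|\le e^{M/2}}\chi(S_y)\,.
\]
It has at most $9e^M$ factors, and $\beta\varrho^2\ge M^3$. Lemma~\ref{lem:flat} therefore gives
\begin{equation}\label{eq:bad}
\PP_o\big(|S_y-o|\ge\varrho/6\text{ for some }|y|\le e^{M/2}\big)\le Ce^{M-cM^2}\,.
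\end{equation}
On the support of $\Xi$, every series $\Phi$ in the sites $|y|\le e^{M/2}$ satisfies
\begin{equation}\label{eq:eval}
|\Phi|\le\|\Phi\|\,,\qquad\big|\Phi-[\Phi]\big|\le3^{-M}\|\Phi\|\,.
\end{equation}
We write $\Phi(0)$ for the series in $T$ obtained by setting $\pi=0$.

\begin{lemma}[One Step]\label{lem:step}
Let $\Phi=[\Phi]$ be a scalar series in the sites $|y|\le r$, where $r\ge1$ and $e^{2m}r\le e^{M/2}$. There is a series $\Phi'=[\Phi']$ in the sites $|y|\le e^{2m}r$, with coefficients independent of $\beta$ and of the Gibbs measure, such that $\|\Phi'\|\le\frac12\|\Phi\|$ and
\begin{equation}\label{eq:step}
\big|\av{\Xi\Phi}_o-\Phi(0)-\av{\Xi\Phi'}_o\big|\le C2^{-m}\|\Phi\|\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
The norm is additive over monomials, so we may assume that $\Phi$ is a monomial. If it is a power of $T$, we take $\Phi'=0$ and use \eqref{eq:bad}. Otherwise $\Phi=\pi_x^{\alpha_0}\Psi$, with $\|\Psi\|=\varrho^{-1}\|\Phi\|$.

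Let $\psi=\phi\,e_{\alpha_0}$, where $\phi$ is the flow from $0$ to $x$ in the ball $|y|\le r$ given by Lemma~\ref{lem:flow}. Since $\pi_0=0$ in the pinned state, we have
\[
(\psi,\nabla\pi)=\pi_x^{\alpha_0}\,,\qquad\|\psi\|_2\le CM^{1/2}\,,\qquad\|\psi\|_1\le CrM^{1/2}\,.
\]
Take $U$ from Proposition~\ref{prop:dyson} with $R=e^mr$, and set
\[
v_z^\alpha=\big(\psi,Ue_\alpha(\gamma_z-\gamma_0)\big)\,,\qquad
\Theta=\sum_{z,\alpha}\big(\psi,(D_z^\alpha U)e_\alpha\gamma_0\big)\,.
\]
By Lemma~\ref{lem:kernel}~i), the Schur test, \eqref{eq:Pi} and \eqref{eq:D},
\begin{equation}\label{eq:v}
\|v_z\|\le CM\,,\qquad\|\Theta\|\le CM^2\varrho^{-1}\,.
\end{equation}
Only $\|\psi\|_2$ enters here, so no power of $r$ is lost. We define
\[
\widetilde\Phi=T\Big(\sum_zv_z\cdot D_z\Psi-\Theta\Psi\Big)\,,\qquad\Phi'=[\widetilde\Phi]\,.
\]
Then $\|\widetilde\Phi\|\le CtM^2\varrho^{-2}\|\Phi\|\le CM^{-1}\|\Phi\|\le\frac12\|\Phi\|$. All sites that occur here and below, apart from those in $\Xi$, satisfy $|y|\le r+5RM+4R+1\le e^{2m}r$.

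With $\omega(b')=\sum_bU(b,b')^\top\psi(b)$, the function $z\mapsto v_z$ equals $\Gamma*\nabla^*\omega$ up to a term independent of $z$. Hence $\nabla v=\Pi\omega$. Using \eqref{eq:A}, \eqref{eq:Pi} and \eqref{eq:dyson}, we find on the support of $\Xi$
\[
(\nabla v,J)=(\psi,U\Pi J)
=\pi_x^{\alpha_0}+T(\psi,Y)+(\psi,Z)-\big(\psi,U\nabla(p*\pi)\big)\,.
\]
On the other hand, $\sum_zD_z\cdot v_z=(\psi,Y)-\Theta$. We have $v_0=0$, and $v_z$ is the same for all but finitely many $z$. We may therefore apply \eqref{eq:ibp} to the smooth functions $\Xi\Psi v_z$. The two terms containing $Y$ cancel, and we are left with
\begin{align}
\av{\Xi\Phi}_o={}&\av{\Xi\widetilde\Phi}_o+T\sum_z\av{\Psi\,v_z\cdot D_z\Xi}_o\label{eq:e1}\\
&-\av{\Xi\Psi\,(\psi,Z)}_o+\big\langle\Xi\Psi\,\big(\psi,U\nabla(p*\pi)\big)\big\rangle_o\,.\label{eq:e2}
\end{align}
By \eqref{eq:eval}, replacing $\widetilde\Phi$ by $\Phi'$ costs at most $3^{-M}\|\Phi\|$. The second term in \eqref{eq:e1} is supported on the event in \eqref{eq:bad}, so by \eqref{eq:v} it is at most $Ce^{2M-cM^2}\|\Phi\|$.

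Since $Z\equiv0$ and $r\le e^{M/2}$, the first term in \eqref{eq:e2} is at most
\[
C\|\Psi\|\,\|\psi\|_1\,3^{-M}\le CM^{3/2}e^{M/2}3^{-M}\|\Phi\|\,.
\]
By Lemma~\ref{lem:prop}, $|\nabla(p*\pi)|\le C\varrho/R$ on the relevant bonds. The last term is thus at most
\[
C\|\Psi\|\,\|\psi\|_1\,\varrho/R\le CM^{1/2}e^{-m}\|\Phi\|\,.
\]
As $M=6m^2$, all four errors are bounded by $C2^{-m}\|\Phi\|$. Since $\Phi(0)=0$, this proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
In the chart \eqref{eq:graph}, $F$ is a series with $\|F\|\le C_f$, whatever the positions $x_i$. Set $\Phi_0=[F]$. Lemma~\ref{lem:ibp}~i), \eqref{eq:bad} and \eqref{eq:eval} give
\[
|\av F-\av{\Xi\Phi_0}_o|\le C_f2^{-m}\,.
\]
For $0\le j<m$, we define $\Phi_{j+1}=\Phi_j'$ by Lemma~\ref{lem:step} with $r=e^{2mj}\ell$. This is allowed because $e^{2m^2}\ell\le e^{3m^2}=e^{M/2}$. We obtain $\|\Phi_j\|\le2^{-j}C_f$. The polynomial
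\[
P_m^L=\sum_{j<m}\Phi_j(0)
\]
has norm at most $2C_f$, which implies \eqref{eq:P1}. Summing \eqref{eq:step} over $j$ and using $|\av{\Xi\Phi_m}_o|\le2^{-m}C_f$ gives \eqref{eq:P2}.

The construction for $\Z^2$ involves only the sites $|y|\le e^{3m^2}$. If $L\ge10e^{3m^2}$, this box embeds in the torus. Lemmas~\ref{lem:ibp} and \ref{lem:flat} hold there as well, so we can use the same series $\Phi_j$.
\end{proof}

\subsection{Removal of the Cutoffs}\label{sec:removal}

It remains to turn the polynomials $P_m^L$ into a single series. This is a standard argument from the theory of Gevrey asymptotics.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m_0$ be the smallest value of $m$ allowed in Theorem~\ref{thm:poly}, so that $m_0^{10}\le C\log^5\ell$. Set $Q_{m_0}=P_{m_0}^L$, and $Q_m=P_m^L-P_{m-1}^L$ for $m>m_0$.

A Gibbs measure of the required kind exists for every $T$. Thus, for $m>m_0$, Theorem~\ref{thm:poly} bounds $|Q_m|$ by $2C_f$ on the disc $|\zeta|\le t_m$ and by $3C_f2^{-m}$ on the segment $[0,t_m/9]$. In the slit disc, the harmonic measure of this segment is bounded below on $|\zeta|\le t_m/2$ by a universal positive constant. By the two-constants theorem, there is a universal $\theta\in(0,\log2)$ such that
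\[
|Q_m(\zeta)|\le C_f\eta_m\quad\text{for }|\zeta|\le t_m/2\,,
\]
where $\eta_{m_0}=1$ and $\eta_m=e^{-\theta m}$ for $m>m_0$. By Cauchy's estimate, the coefficients $q_{m,j}$ of $Q_m$ satisfy
\begin{equation}\label{eq:q}
|q_{m,j}|\le C_f\eta_m(2/t_m)^j\,.
\end{equation}
We define $c_j^L(F)=\sum_{m\ge m_0}q_{m,j}$. The bound \eqref{eq:q} is summable in $m$ and uniform in $L$, and each $q_{m,j}$ equals its value at $L=\infty$ once $L$ is large. Hence $c_j^L(F)\to c_j^\infty(F)$.

Fix $T$ and $k$, and set $s_m=18T/t_m$. Let $m_1$ be the smallest $m\ge m_0$ with $s_m>2$. By \eqref{eq:q},
\begin{align*}
\Big|Q_m(T)-\sum_{j<k}q_{m,j}T^j\Big|&\le C_f\eta_ms_m^k&&\text{for }m_0\le m<m_1\,,\\
\Big|\sum_{j<k}q_{m,j}T^j\Big|&\le C_f\eta_ms_m^k&&\text{for }m\ge m_1\,.
\end{align*}
Moreover,
\[
\Big|\av F-\sum_{m_0\le m<m_1}Q_m(T)\Big|\le C_f\eta_{m_1}\le C_f\eta_{m_1}s_{m_1}^k\,.
\]
This follows from \eqref{eq:P2} if $m_1>m_0$, and from $|F|\le C_f$ otherwise. The left side of \eqref{eq:main} is therefore at most
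\[
C_f(CT)^k\Big(m_0^{10k}+\sum_{m\ge1}e^{-\theta m}m^{10k}\Big)\,.
\]
The last sum is bounded by $(Ck)^{10k}$, which proves the claim.
\end{proof}

\appendix

\section{Flows and the Regularized Propagator}

\begin{lemma}[Flows]\label{lem:flow}
Let $Q$ be a ball of radius $r\ge1$ around a site or a bond, and let $y,z$ be sites of $Q$. There is a flow $\phi$ from $y$ to $z$, supported in $Q$, with $\|\phi\|_2^2\le C\log(2+r)$.
\end{lemma}

\begin{proof}
In $\Z^2$, the ball is a rectangle whose side lengths differ by at most one. Let $\Delta_Q$ be its graph Laplacian, and set $\phi=\nabla(-\Delta_Q)^{-1}(\delta_z-\delta_y)$ on the bonds of $Q$. The normalized eigenfunctions of $-\Delta_Q$ are products of cosines and are bounded by $C/r$. They are labeled by $k\in\mathbb N_0^2$ with $|k|\le Cr$, and their eigenvalues are at least $c|k|^2/r^2$. Hence $\|\phi\|_2^2\le C\sum_{0<|k|\le Cr}|k|^{-2}$.

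On a torus we may assume $r\le L/2$ and project the flow from $\Z^2$. Each bond has at most four preimages in the rectangle.
\end{proof}

\begin{lemma}[Regularized Propagator]\label{lem:prop}
For $R\ge16$ there are real even functions $\Gamma,p$ on $\Lambda$, vanishing for $|y|>4R$, such that $-\Delta\Gamma=\delta_0-p$ and
\[
\|\nabla\Gamma\|_2^2\le C\log R\,,\qquad\|\nabla p\|_1\le C/R\,.
\]
The kernel $\Pi=\nabla\Gamma*\nabla^*$ has range $4R$, and $\nw\Pi\le C\log R$.
\end{lemma}

\begin{proof}
First let $L\ge8R$. Fix a smooth even function $\vartheta$ on $\R^2$ that equals $1$ for $|y|\le1/4$ and $0$ for $|y|\ge1/2$. Set
\[
\Gamma=\vartheta_R\,u\,,\qquad\vartheta_R(y)=\vartheta(y/R)\,,\qquad u=\frac{\log R}{2\pi}+\kappa-a\,.
\]
By \eqref{eq:a}, the differences of $u$ of order $j=1,2$ are $O((1+|y|)^{-j})$, and $u$ is bounded where $\vartheta_R$ varies. Hence the differences of $\Gamma$ obey the same bounds. This gives the estimate on $\nabla\Gamma$. It also shows that the restriction of $\Pi$ to distances in $(2^{j-1},2^j]$ has $N_{\rm w}(\,\cdot\,,2^j)\le C$, so that $\nw\Pi\le C\log R$. Finally,
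\[
p(y)=u(y)\Delta\vartheta_R(y)+\sum_{y'\sim y}\big(\vartheta_R(y')-\vartheta_R(y)\big)\big(u(y')-u(y)\big)\,.
\]
This function is supported in $|y|\le R$, with $|p|\le CR^{-2}$ and $|\nabla p|\le CR^{-3}$.

Now let $L<8R$, so that all distances are less than $4R$. We take the torus Green function $\Gamma=\Gamma_L$ with mean zero, for which $p=L^{-2}$ and $\nabla p=0$. Its Fourier series gives $\|\nabla\Gamma_L\|_2^2=\Gamma_L(0)\le C\log L$. To bound $\nw\Pi$ we may assume $L\ge128$. Let $\Gamma',p',\Pi'$ be the objects constructed above for the scale $L/8$. Then $\Gamma_L-\Gamma'-\Gamma_L*p'$ is harmonic, hence constant. Thus $\Pi-\Pi'$ is the composition of $\Pi$ with convolution by $p'$. Since $\Pi$ is now an orthogonal projection, the rows of this kernel have $\ell^2$-norm at most $\|p'\|_2\le C/L$. It has range $L$, so $\nw{\Pi-\Pi'}\le C$.
\end{proof}

\section{The Second-Order Coefficient}\label{app:second}

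We prove \eqref{eq:second}. By Theorem~\ref{thm:main} with $k=3$, it suffices to compute the coefficients at fixed $L<\infty$ and then let $L\to\infty$. In this appendix, $a=\Gamma_L(0)-\Gamma_L$ is the potential kernel of the torus. It converges pointwise to \eqref{eq:a} and satisfies $-\Delta a=L^{-2}-\delta_0$. A bar denotes the average over the two endpoints of a bond.

We have $\cG(x)=1-\frac12\av{|S_x-o|^2}_o$. Substitute $\pi=\sqrt T\xi$ in \eqref{eq:graph}. Up to terms of order $T^{3/2}$, we get $\beta H=\frac12\|\nabla\xi\|_2^2+TV$, and the density of the volume form is proportional to $1+TV_0$, where
\[
V=\frac12\sum_b|\II(\bar\xi,\nabla\xi)|^2\,,\qquad
V_0=\frac12\sum_{y,\alpha}|\II(\xi_y,e_\alpha)|^2\,.
\]
Let $\E$ be the Gaussian expectation with $\xi_0=0$. Each component of $\xi$ has covariance $u(y):=\E\,\xi_x^\alpha\xi_y^\alpha=a(x)+a(y)-a(x-y)$. Laplace's method gives $\av{|S_x-o|^2}_o=2na(x)T+\Upsilon T^2+o(T^2)$, with
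\[
\Upsilon=\tfrac14\E|\II(\xi_x,\xi_x)|^2+\Cov(|\xi_x|^2,V_0-V)\,.
\]
By Wick's rule, the first term equals $(h_1+2h_2)a(x)^2$.

On each bond, $\E(\nabla\xi^\alpha)^2=\sigma:=(1-L^{-2})/2$, $\E\,\bar\xi^\alpha\nabla\xi^\alpha=\nabla a$, and $\E(\bar\xi^\alpha)^2=2\bar a-\sigma/4$. The covariance of $|\xi_x|^2$ with a polynomial is the sum over $\alpha$ of its expected second derivatives in the directions $ue_\alpha$. Hence $\Cov(|\xi_x|^2,V_0)=h_2\|u\|_2^2$ and
\[
\Cov(|\xi_x|^2,V)=h_2\sum_b\Big(\sigma\bar u^2+\big(2\bar a-\tfrac\sigma4\big)(\nabla u)^2+2\bar u\nabla u\nabla a\Big)
+2h_1\sum_b\bar u\nabla u\nabla a\,.
\]
Set $q=L^{-2}\|u\|_2^2$. From $-\Delta u=\delta_x-\delta_0$ and $u(0)=0$ we obtain
\begin{gather*}
\sum_b(\nabla u)^2=2a(x)\,,\qquad\sum_b\bar u^2=2\|u\|_2^2-\frac{a(x)}2\,,\\
2\sum_b\bar u\nabla u\nabla a=(\nabla(u^2),\nabla a)=q\,,\\
\sum_b\big(\bar a(\nabla u)^2+\bar u\nabla u\nabla a\big)=(\nabla u,\nabla(au))=2a(x)^2\,.
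\end{gather*}
Therefore $\Cov(|\xi_x|^2,V)=h_2\big(\|u\|_2^2-q-\sigma a(x)+4a(x)^2\big)+h_1q$, and
\[
\Upsilon=h_1\big(a(x)^2-q\big)+h_2\big(q-2a(x)^2+\sigma a(x)\big)\,.
\]
The function $u-a(x)=\Gamma_L(\,\cdot-x)-\Gamma_L$ has mean zero and $\ell^2$-norm at most $C|x|\sqrt{\log L}$. Thus $q-a(x)^2\to0$ as $L\to\infty$, and $\Upsilon$ converges to $h_2(a(x)/2-a(x)^2)$, with $a$ given by \eqref{eq:a}. This proves \eqref{eq:second}.

\end{document}
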